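# The energy-critical Schrödinger equation on three-manifolds with a convex function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing quintic Schrödinger equation is globally well-posed for arbitrary data in $H^1(M)$ when $M$ is a three-manifold of bounded geometry carrying a single non-degenerate convex function. No model at infinity, sign of curvature or rate of volume growth is assumed, and geodesics may be trapped in the level sets of the function. We also obtain the scale-invariant Strichartz inequality $\|e^{it\Delta}f\|_{L^4([0,1];L^\infty)}\le C\|f\|_{H^1}$ on these manifolds. The linear estimate comes from an interaction Morawetz inequality in one variable. The nonlinear theorem is proved without an extinction lemma: waves are allowed to refocus, but repeated concentration is shown to use up a monotone quantity.

## 1. Introduction

This paper solves the Cauchy problem for large data for
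$$iu_t+\Delta u=F(u):=|u|^4u,\qquad u(0)\in H^1(M),\tag{1.1}$$
on a class of manifolds defined by convexity alone. Throughout, $(M,g)$ is a complete connected three-manifold of *bounded geometry*: the injectivity radius is positive, and the curvature tensor and each of its covariant derivatives are bounded.

**Definition 1.1.** An *escape function* on $M$ is a smooth convex function $\phi$ such that

1. $|\nabla\phi|$ and $|\operatorname{Hess}\phi|$ are bounded;
2. $|\nabla\phi|\ge c>0$ outside a compact set;
3. no geodesic $[0,\infty)\to M$ stays in the critical set $\{\nabla\phi=0\}$, which may be empty.

**Example 1.2.** The following manifolds, when they have bounded geometry, carry escape functions.

(a) Non-trapping manifolds whose ends have the form $dr^2+h(r)$ with $0\le\partial_rh\le Ch$. Take a convex non-decreasing function of $r$ that is constant inside and linear far out. This covers conic, hyperbolic and paraboloidal ends, and ends that approach no model at all.

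(b) Simply connected manifolds without focal points, in particular those of non-positive curvature. Take $\sqrt{1+d(x_0,\cdot)^2}$.

(c) Convex hypersurfaces of $\mathbb R^4$ on which some height function is proper and has a unique minimum.

(d) Metrics $ds^2+h(s)$ on $\mathbb R\times\Sigma$ with $0\le\partial_sh\le Ch$, for any surface $\Sigma$. Take $\phi=s$.

**Theorem 1.3.** *If $M$ has an escape function, then*
$$\|e^{it\Delta}f\|_{L^4([0,1];L^\infty(M))}\le C\|f\|_{H^1(M)}.\tag{1.2}$$

**Theorem 1.4.** *If $M$ has an escape function, then (1.1) has a unique global solution in $C(\mathbb R;H^1)\cap L^4_{loc}(\mathbb R;L^\infty)$ for every $u(0)\in H^1(M)$. On bounded time intervals the data-to-solution map is Lipschitz on bounded sets, and*
$$\|u\|_{L^4([0,1];L^\infty)}\le C(\|u(0)\|_{H^1}).$$

We now place these results among earlier ones. Hassell, Tao and Wunsch [HTW1] used the interaction Morawetz inequality of [CKSTT1] to prove a sharp $L^4$ estimate on non-trapping asymptotically conic manifolds. They deduced (1.2) with $H^{1+\varepsilon}$ on the right. They asked whether $\varepsilon$ could be removed, so as to solve (1.1) for small energy, and what holds on general non-trapping manifolds.

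Lossless Strichartz estimates are now known for Euclidean, conic and hyperbolic ends [ST, HTW2, HZ, Bou], also with some hyperbolic trapping [BGH, HSTZ, Zh]. Those proofs use the model at infinity. Without one, the general bound of [BGT] gives (1.2) with $H^{5/4+\varepsilon}$, and non-positive curvature yields a logarithmic improvement [HSTZ]. The use of (1.2) for the local theory of (1.1) is as in [BSS].

For large data the basic result is the following theorem, which we use as a black box.

**Theorem 1.5** ([CKSTT2]). *For data in $\dot H^1(\mathbb R^3)$, equation (1.1) on $\mathbb R^3$ has a unique global solution $V\in C\dot H^1\cap L^{10}_{t,x}$. Its $L^{10}_{t,x}$ norm is bounded in terms of its energy $E(V)$. There is $V_+$ with $\|V(t)-e^{it\Delta}V_+\|_{\dot H^1}\to0$ as $t\to+\infty$, and $\frac12\|\nabla V_+\|_2^2=E(V)$.*

Global well-posedness has been transferred from $\mathbb R^3$ to $\mathbb H^3$, $\mathbb T^3$, $\mathbb S^3$, exteriors of convex obstacles, and non-trapping compact perturbations of $\mathbb R^3$ [IPS, IP, PTW, KVZ, J]. Each of these transfers rests on an *extinction lemma*, which says that a linear wave leaving a point does not refocus. We do not know whether such a lemma holds under Definition 1.1, and we do not use one.

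Our argument starts from the fact that the slope of $\phi$ along a geodesic is monotone and bounded. We call its total variation the *turning*. For Theorem 1.3 we apply an interaction Morawetz inequality to $\phi(x)-\phi(y)$, in the spirit of the one-dimensional identities of [PV], and combine it with short-time dispersion in the other two directions.

For Theorem 1.4 we show that a minimal counterexample must turn by a definite amount whenever it concentrates sufficiently many times. This is done by testing it against linear waves that are damped wherever they turn. A frequency-localized Morawetz inequality then bounds the total turning. Induction on energy and frequency localization come from [Bo, CKSTT2], and the long-time estimate of Section 7 is modelled on [Dod, KV].

**Notation.** We rescale $g$ so that the injectivity radius exceeds $10$ and $d(x,\cdot)$ is convex on $B(x,2)$. Let $H=-\Delta$. Frequencies $N,K\ge1$ are dyadic. We write $\Pi_{\le N}=1_{[0,N^2]}(H)$ and $u_{\le N}=\Pi_{\le N}u$, and define $u_{>N}$ and $u_N=u_{\le N}-u_{\le N/2}$ accordingly, with $u_1=u_{\le1}$. Set $\|f\|_{H^s_N}=\|(1+H/N^2)^{s/2}f\|_2$. Bernstein's inequalities follow from the elliptic estimate
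$$\sup_{B(x,1/N)}|f|\lesssim N^{3/2}\big(\|f\|_{L^2(B(x,2/N))}+N^{-2}\|\Delta f\|_{L^2(B(x,2/N))}\big)\tag{1.3}$$
and its higher-order versions. We fix $q=400$.

## 2. Positive commutators and Morawetz identities

For a real function $a$ on a Riemannian manifold, let $\gamma_a=-i(\nabla a\cdot\nabla+\frac12\Delta a)$. This operator is symmetric, and
$$[\Delta,a]=2i\gamma_a,\qquad i[\Delta,\gamma_a]=2\operatorname{div}(\operatorname{Hess}a\,\nabla)+\tfrac12\Delta^2a.\tag{2.1}$$
Hence, if $iu_t+\Delta u=f$,
$$\frac d{dt}\langle\gamma_au,u\rangle=2\int\operatorname{Hess}a(\nabla u,\nabla\bar u)-\frac12\int\Delta^2a\,|u|^2+2\operatorname{Re}\langle f,i\gamma_au\rangle.\tag{2.2}$$
For $f=F(u)$ the last term equals $\frac23\int\Delta a\,|u|^6$.

We have no bound on $\Delta^2\phi$, so we smooth $\phi$ at scale $N^{-1/2}$. The next lemma is proved in Appendix I.

**Lemma 2.1.** *There are functions $\phi_N$ with*
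$$|\phi_N-\phi|\lesssim N^{-1},\qquad|\nabla(\phi_N-\phi)|\lesssim N^{-1/2},\qquad|\nabla^{2+j}\phi_N|\lesssim_jN^{j/2}\quad(j\ge0),$$
*such that $A_N:=\operatorname{Hess}\phi_N+CN^{-1}g\ge\pm\operatorname{Hess}\phi_N$. On compact sets, $\phi_N-\phi=O(N^{-1})$ in every $C^k$.*

For a symmetric tensor $A\ge0$, write $\|f\|_A^2=\int A(\nabla f,\nabla\bar f)$.

The critical set of $\phi$ is its set of minima. It is compact, and every geodesic starting there leaves it. By compactness it has a compact neighbourhood $K_0$ such that, for some $T_0$,
$$\int_0^{T_0}\operatorname{Hess}\phi(\dot c,\dot c)\,ds\gtrsim1\tag{2.3}$$
for all unit speed geodesics $c$ starting in or near $K_0$.

By a *wave of frequency at most $N$* we mean $e^{it\Delta}f$ with $f=f_{\le N}$ and $\|f\|_2\lesssim1$.

**Lemma 2.2.** *$M$ is covered by finitely many sets $\Omega$ with the following property. For each large $N$ there are a function $b$, within $O(1/N)$ of a function independent of $N$, and a bounded tensor $A\ge\pm\operatorname{Hess}b$, such that*

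- *$|\nabla b|\lesssim1$ and $|\nabla^{2+j}b|\lesssim N^{j/2}$;*
- *$|\nabla b|\gtrsim1$ on a fixed neighbourhood of $\Omega$;*
- *$\int_{-2}^2\|u\|_A^2\,dt\lesssim N$ for every wave $u$ of frequency at most $N$.*

*Proof.* Identity (2.2) with $a=\phi_N$ gives $\int\|u\|^2_{A_N}dt\lesssim N$. So $(b,A)=(\phi_N,A_N)$ serves outside any neighbourhood of the critical set.

Near the critical set we use an escape symbol, as in [CKS, Doi]. Let $G_s$ be the geodesic flow on $S^*M$. Let $m=\chi\operatorname{Hess}\phi(\xi,\xi)$, where $\chi\in C_c^\infty$ is non-negative and equals $1$ within distance $T_0+1$ of $K_0$. Put
$$k=\int_0^{T_0}(1-s/T_0)\,m\circ G_s\,ds.$$
The derivative of $k$ along the flow is $-m+T_0^{-1}\int_0^{T_0}m\circ G_s\,ds$. The last term is non-negative, and by (2.3) it is bounded below near $K_0$.

Extend $k$ homogeneously of degree one, quantize it and commute with $H$. The sharp Gårding inequality gives
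$$\int\!\!\int_{K_0}|\nabla u|^2\,dt\lesssim N+\int\!\!\int\chi\operatorname{Hess}\phi(\nabla u,\nabla\bar u)\,dt\lesssim N.$$
So on small balls covering the critical set we may take $A=C1_{K_0}g$ and any $b\in C_c^\infty(K_0)$ whose gradient does not vanish on the closed ball. ∎

**Lemma 2.3** (Interaction inequality). *Let $u,v$ be waves of frequency at most $N$. Let $b$ be as in Lemma 2.2, $\gamma=\gamma_b$, and $N^{-1/3}\le\ell\le1$. Then*
$$\int_{-2}^2\iint_{|b(x)-b(y)|\lesssim\ell}|\gamma u(x)\,v(y)-u(x)\,\gamma v(y)|^2\,dx\,dy\,dt\lesssim\ell N.$$

*Proof.* Apply (2.2) on $M\times M$ to $U=u(x)v(y)$, with $a=h(b(x)-b(y))$ and $h(s)=(\ell^2+s^2)^{1/2}$. The boundary terms are $O(N)$, and $|\Delta^2a|\lesssim\ell^{-3}+\ell^{-1}N^{1/2}+N\lesssim N$.

The Hessian term consists of $h''|(\nabla b(x)\cdot\nabla_x-\nabla b(y)\cdot\nabla_y)U|^2$ and terms containing $h'\operatorname{Hess}b$. The latter contribute $O(N)$ by Lemma 2.2. Finally, $h''\gtrsim1/\ell$ on the region of integration, and the zeroth order part of $\gamma$ contributes $O(1)$. ∎

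## 3. Littlewood-Paley reduction

Fix one of the sets $\Omega$, and put
$$\lambda=N^{-1/20},\qquad\tau=\lambda/N.$$
We divide $[0,1]\times\Omega$ into *$N$-cells*
$$Q=I\times\{x\in\Omega:s\le b(x)<s+\lambda\},\qquad|I|=\tau,\quad s\in\lambda\mathbb Z.$$

**Proposition 3.1.** *For waves of frequency at most $N$ and $3\le p\le6$,*
$$\sum_Q\|u\|^4_{L^pL^\infty(Q)}\lesssim N^{6-8/p},\tag{3.1}$$
$$\|u\|_{L^4([0,1];L^q)}\lesssim N^{1-3/q}.\tag{3.2}$$

For bounded $N$ this follows from (1.3). The remaining case is treated in the next section.

*Proof of Theorem 1.3.* Let $u,v$ be waves of frequency at most $N$ and $K$ respectively, with $K\le N$. A $K$-cell meets $O((N/K)^{1/20})$ of the spatial slabs and $O((N/K)^{21/20})$ of the time intervals that make up the $N$-cells. By Hölder's inequality in the time intervals and (3.1),
$$\sum_{N\text{-cells}}\|v\|^4_{L^6L^\infty(Q)}\lesssim(N/K)^{1/20+7/20}K^{14/3}.$$
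By Cauchy-Schwarz and (3.1) with $p=3$,
$$\|uv\|^2_{L^2L^\infty(\Omega)}\le\sum_Q\|u\|^2_{L^3L^\infty(Q)}\|v\|^2_{L^6L^\infty(Q)}\lesssim N^{5/3}K^{7/3}(N/K)^{1/5}.$$
Summing over the sets $\Omega$ gives
$$\|uv\|_{L^2L^\infty}\lesssim(K/N)^{1/15}NK.\tag{3.3}$$
For $u=e^{it\Delta}f$ we have $\|u\|^2_{L^4L^\infty}\le\sum_{N,K}\|u_Nu_K\|_{L^2L^\infty}$. By (3.3) and Schur's test this is $O(\|f\|_{H^1}^2)$. ∎

## 4. The estimate at a single frequency

Let $S=e^{-H/N^2}$. On an interval $I$ of length $\tau$ define
$$\|z\|_Y=\|z\|_{L^\infty(I;H_N^{-2})}+\|(i\partial_t+\Delta)z\|_{L^1(I;H_N^{-2})}.$$
Up to a constant, the first term may be replaced by its value at any one time. The following short-time estimate is proved in Appendix I.

**Lemma 4.1.** *We have $\|Sz\|_{L^4(I;L^4)}\lesssim N^{1/4}\|z\|_Y$. If moreover $\|z\|_Y+\|z\|_{L^\infty L^2}\lesssim1$, then for all $\kappa\in\mathbb C$ and $3\le p\le6$,*
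$$\|Sz\|^2_{L^p(I;L^\infty(\Omega))}\lesssim N^{2-4/p}\|z\|_Y\big(\|(\gamma-\kappa)z\|_Y+\lambda N^{1/2}\big).\tag{4.1}$$

*Proof of Proposition 3.1.* Write $u=Sv$, where $v$ is again a wave of frequency at most $N$.

The kernel of $S$ has Gaussian decay at scale $1/N$. So, when estimating $Sf$ on part of a cell, we may multiply $f$ by a cutoff equal to $1$ within distance $\lambda^2$ of that part. For the functions $f$ used below, the error is $O(N^{-10}\|e^{-|b-s|}v\|_2)$ in $L^2\cap L^\infty$. This is negligible after summation over the cells, and we omit it.

We shall use the identity
$$\|f\|^2\min_{\kappa\in\mathbb C}\|h-\kappa f\|^2=\tfrac12\|h\otimes f-f\otimes h\|^2,\tag{4.2}$$
valid in any $L^2$ space.

**Step 1: a velocity for each cell.** Let $Q^*=I\times\{|b-s|\le C_0\lambda\}$ with $C_0$ large. We claim that there are real numbers $\kappa=\kappa_Q=O(N)$, with implied constant independent of $C_0$, such that the quantities
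$$\alpha=\tau^{-1/2}\|v\|_{L^2(Q^*)},\qquad\beta=\tau^{-1/2}\|(\gamma-\kappa)v\|_{L^2(Q^*)},$$
$$\delta=\lambda N^{1/2}+N\tau^{1/2}\|A^{1/2}\nabla v\|_{L^2(Q^*)}$$
satisfy
$$\sum_Q\alpha^2\beta^2\lesssim N^2,\qquad\sum_Q\alpha^2\delta^2\lesssim\lambda N^2.\tag{4.3}$$
The second bound follows from $\alpha\lesssim1$, $\sum\alpha^2\lesssim1/\tau$ and Lemma 2.2.

For the first, let $z=\chi_*v$, where $\chi_*$ is a cutoff in $(b-s)/\lambda$ equal to $1$ on $Q^*$. Let $\kappa$ minimize $\|(\gamma-\kappa)z\|_{L^2(I\times M)}$. It is real because $\gamma$ is symmetric. Apply (4.2) in $L^2(I\times M)$ and sum over the cells. Lemma 2.3, for the pairs $v(t),v(t+t')$ with $|t'|\le\tau$, gives
$$\sum\alpha^2\beta^2\lesssim\tau^{-1}(\lambda N+\lambda^{-2})\lesssim N^2.$$

It remains to bound $\kappa$. For $h\in C_c^\infty$, finite propagation speed gives $\|[\chi_*,h(H/N^2)]\|\lesssim1/(N\lambda)$. Hence $\|\chi_*Hv\|_2\lesssim N^2\|z\|_2+N/\lambda$, and an integration by parts yields
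$$\|\gamma z\|_2\le CN\|z\|_2+C/\lambda.$$
If $|\kappa|>2CN$, this forces $\tau^{-1/2}\|\gamma z\|_{L^2(I\times M)}\lesssim1/\lambda$. We then replace $\kappa$ by $0$. Such cells contribute $O(\lambda^{-2}/\tau)$ to the first sum in (4.3), which is acceptable.

**Step 2: proof of (3.1).** Let $\chi$ be a cutoff in $(b-s)/\lambda$, equal to $1$ near $Q$ and supported well inside $Q^*$. Since $[\Delta,\chi]v=2\operatorname{div}(v\nabla\chi)-v\Delta\chi$ and $N\tau/\lambda=1$, we have $\|\chi v\|_Y\lesssim\alpha$.

For any constant $\kappa'$, the function $(\gamma-\kappa')v$ solves the Schrödinger equation with source $[\Delta,\gamma]v$. By (2.1) and the bound $|\operatorname{Hess}b\,\nabla v|\lesssim|A^{1/2}\nabla v|$, this source has $L^1H_N^{-2}$ norm $O(\delta)$ after localization to $Q^*$. Thus $\|\chi(\gamma-\kappa)v\|_Y\lesssim\beta+\delta$. Also $\|[\gamma,\chi]v\|_Y\lesssim1/\lambda\le\delta$.

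By (4.1),
$$\|u\|^2_{L^pL^\infty(Q)}\lesssim N^{2-4/p}\alpha(\beta+\delta),$$
and (3.1) follows from (4.3).

**Step 3: a decomposition.** For $1\le L\le\lambda^{-1/2}$ we shall write $u=u^1_L+u^2_L$ on $[0,1]\times\Omega$, with
$$\|u^1_L\|_{L^4L^\infty}\lesssim L^{-1/8}N,\qquad\|u^1_L\|_{L^\infty L^2}\lesssim1,\qquad\|u^2_L\|_{L^4L^4}\lesssim L^{1/2}N^{1/4}.\tag{4.4}$$

Put $\mu=N/L$, and fix $\eta\in C_c^\infty(-1,1)$ with integral $1$. For each cell let
$$R=\int\eta(r)e^{ir(\gamma-\kappa)/\mu}\,dr.$$
The group $e^{ir\gamma}$ is the unitary pullback by the flow of $\nabla b$. So $R$ moves supports by $O(1/\mu)$, commutes with $\gamma$, and is bounded on $H^s_N$ for $|s|\le2$. Integration by parts in $r$ and (2.1) give
$$\|(\gamma-\kappa)Rf\|_2\lesssim\mu\|f\|_2,\qquad\|[\Delta,R]f\|_{H_N^{-2}}\lesssim N^2\mu^{-1}\|f\|_2.\tag{4.5}$$
Note that $\tau N^2/\mu=\lambda L\le1/L$. Moreover $1-R=\mu^{-1}R'(\gamma-\kappa)$, where $R'$ is defined like $R$ with a bounded function in place of $\eta$. All these properties except the first bound in (4.5) also hold for $R'$.

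On $Q$ set $u^1_L=SRv$ and $u^2_L=S(1-R)v$. The second bound in (4.4) is immediate. As in Step 2,
$$\|\chi(1-R)v\|_Y\lesssim\min\big(\alpha,(\beta+\delta)/\mu\big).$$
Lemma 4.1 and (4.3) therefore give
$$\|u^2_L\|_{L^4L^4}^4\lesssim N\mu^{-2}\sum\alpha^2(\beta+\delta)^2\lesssim NL^2.$$

To estimate $u^1_L$, put $\ell=\lambda L^{-1/2}$ and cover $Q$ by $O(L^{1/2})$ moving slabs $\{|b-s'-2\kappa t|\le\ell\}$ with bounded overlap. They lie well inside $Q^*$ if $C_0$ is large. Let $\theta=\theta((b-s'-2\kappa t)/\ell)$ be a cutoff to such a slab. By (2.1),
$$(i\partial_t+\Delta)(\theta f)=\theta(i\partial_t+\Delta)f+2i\ell^{-1}\theta'(\gamma-\kappa)f+O(\ell^{-2})f.$$
We combine this with (4.5) and $\tau\mu/\ell=L^{-1/2}$. Let $\|\cdot\|'$ denote the $L^2$ norm over a fixed enlargement of the slab at a time $t\in I$. Put
$$\alpha'=\|v(t)\|',\qquad\beta'=\|(\gamma-\kappa)v(t)\|',\qquad\beta''=\min_{\kappa'\in\mathbb C}\|(\gamma-\kappa')v(t)\|'.$$
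Then, for every $t\in I$ and $\kappa'\in\mathbb C$,
$$\|\theta Rv\|_Y\lesssim\alpha'+L^{-1/2}\alpha,$$
$$\|(\gamma-\kappa')\theta Rv\|_Y\lesssim\|(\gamma-\kappa')v(t)\|'+L^{-1/2}(\beta+|\kappa'-\kappa|\alpha)+\delta.$$

If $\alpha'\ge L^{-1/4}\alpha$, take $\kappa'$ to be the minimizer, for which $|\kappa'-\kappa|\alpha'\le\beta'$. Otherwise take $\kappa'=\kappa$. In both cases (4.1) gives
$$N^{-1}\|S\theta Rv\|^2_{L^4L^\infty(\Omega)}\lesssim\alpha'\beta''+(\alpha'+L^{-1/4}\alpha)(L^{-1/2}\beta+\delta)+L^{-1/4}\alpha\beta'.$$

Square this, average over $t\in I$, and sum over slabs and cells. By (4.2) and Lemma 2.3 at scale $\ell$, the first term contributes $O(\tau^{-1}\ell N)=O(L^{-1/2}N^2)$. The time averages of $\sum\alpha'^2$ and $\sum\beta'^2$ over the slabs of one cell are $O(\alpha^2)$ and $O(\beta^2)$. So by (4.3) the other terms also contribute $O(L^{-1/2}N^2)$. This proves (4.4).

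**Step 4: proof of (3.2).** Let $L$ run over dyadic numbers up to $L_*\sim N^{1/40}$, and write
$$u=u^2_1+\sum_{L<L_*}(u^1_L-u^1_{2L})+u^1_{L_*}.$$
We have $u^1_L-u^1_{2L}=u^2_{2L}-u^2_L$. Interpolation in (4.4) bounds the $L^4L^q$ norm of this difference by
$$N^{1-3/q}L^{2/q-(1-4/q)/8},$$
which is summable in $L$. The first term is treated in the same way. The last is $O(N^{(1-1/320)(1-2/q)})$, which is $O(N^{1-3/q})$ for $q=400$. ∎

## 5. Overview of proof of Theorem 1.4

For $|I|\le1$ define
$$\|u\|_{X(I)}=\|u\|_{L^\infty(I;H^1)}+\|(i\partial_t+\Delta)u\|_{L^1(I;H^1)},\qquad c_K(u)=\|u_K\|_{X(I)}.$$
Then $\sum c_K(u)^2\lesssim\|u\|_X^2$. By Duhamel's formula, a function in $X$ is a superposition of free waves truncated in time. So (1.2), (3.2) and (3.3) extend to $X$.

By the product rule,
$$\|F(u)-F(v)\|_{H^1}\lesssim m^4\|u-v\|_{H^1}+m^3(\|u\|_{H^1}+\|v\|_{H^1})\|u-v\|_\infty,\tag{5.1}$$
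where $m=\|u\|_\infty+\|v\|_\infty$. The standard contraction and subdivision arguments now give the following.

- There is a unique local solution, and it continues as long as $\|F(u)\|_{L^1H^1}$ stays finite.
- The mass is conserved, and so is $\mathcal E(u)=\frac12\|u\|_{H^1}^2+\frac16\|u\|_6^6$.
- Small data give $\|u\|_X\lesssim\|u(0)\|_{H^1}$.
- *Stability.* Suppose $\|v\|_X\le C_1$, $v$ solves (1.1) up to an error $\varepsilon$ in $L^1H^1$, and $\|u-v\|_{H^1}\le\varepsilon$ at one time. If $\varepsilon\le\varepsilon(C_1)$, then $u$ exists on $I$ and $\|u-v\|_X\lesssim_{C_1}\varepsilon$.
- *Persistence.* If $\|u\|_X\le C_1$, then $\|u\|_{L^\infty H^2}+\|F(u)\|_{L^1H^2}\lesssim_{C_1}\|u(t_0)\|_{H^2}$. Here one uses $\|\nabla u\|_4^2\lesssim\|u\|_\infty\|u\|_{H^2}$.

Let $\mathcal E_c>0$ be the supremum of those $\mathcal E$ for which, for some $t_0>0$, all solutions with $\mathcal E(u)\le\mathcal E$ have uniformly bounded $X$ norm on intervals of length at most $t_0$. Theorem 1.4 is equivalent to $\mathcal E_c=\infty$, so we suppose that $\mathcal E_c<\infty$.

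There is then a sequence of solutions $u=u^{(n)}$, on intervals whose lengths tend to zero, with $\mathcal E(u)\le\mathcal E_c+o(1)$ and $\|F(u)\|_{L^1H^1}\to\infty$. We suppress $n$, and pass to subsequences freely. Constants may now depend on $\mathcal E_c$.

Cut the time interval into consecutive pieces on which $\|F(u)\|_{L^1H^1}=1$. Let $I_1,\dots,I_J$ be the first half of these pieces. Then $J\to\infty$ and $\|u\|_{X(I_j)}\lesssim1$. A *block* is a union of consecutive $I_j$. Put
$$e_K(t)=\|u_{\le K}(t)\|_{H^1}+K\|u_{>K}(t)\|_2\lesssim1.$$

**Proposition 5.1** (Concentration). *For large $n$, each $I_j$ has a frequency $N_j$, a point $x_j$, and a subinterval of length $\gtrsim N_j^{-2}$ on which*
$$|\nabla e^{-H/N_j^2}u(t,x_j)|\gtrsim N_j^{3/2}.\tag{5.2}$$
*Moreover $N_{j+1}\sim N_j$. For each $\eta>0$ there is $\rho>0$ such that, for large $n$, $e_K(t)\le\eta$ whenever $t\in I_j$ and $K\le\rho N_j$.*

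Let $N_*=\min_jN_j$. It tends to infinity, because $N_j^{-2}\lesssim|I_j|\to0$. Let $\sigma=1+1/q$.

**Proposition 5.2** (The high frequencies). *For a block $\mathcal J$ put*
$$B(N)=\inf_{\mathcal J}e_N+\sum_{I_j\subset\mathcal J}\min(1,N/N_j)^\sigma.$$
*For large $n$ we have $\|u_{\le N}\|_{X(\mathcal J)}\lesssim B(N)$, and*
$$(i\partial_t+\Delta)u_{>N}=F(u_{>N})+f_1+f_2,\qquad\|f_1\|_{L^1(\mathcal J;H^1)}+N\|f_2\|_{L^1(\mathcal J;L^2)}\lesssim B(N).$$

**Proposition 5.3** (Concentration forces turning). *There are $J_0$ and $\varepsilon_0>0$ such that, for large $n$, every block $\mathcal J=I_j\cup\dots\cup I_{j+J_0-1}$ satisfies*
$$\int_{\mathcal J}\|u_{>N}\|^2_{A_{N_*}}\,dt\gtrsim1/N_j\qquad\text{for all }N\le\varepsilon_0N_j.$$

*Proof of Theorem 1.4.* Let $N=\varepsilon N_*$, where $\varepsilon\le\varepsilon_0$ is fixed, and let $\Sigma=\sum_{j\le J}N_*/N_j$. On the whole of $I_1\cup\dots\cup I_J$ we have $B(N)\lesssim1+\varepsilon^\sigma\Sigma$.

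Apply (2.2) to $u_{>N}$ with $a=\phi_{N_*}$, and note that $\|u_{>N}\|_2\lesssim1/N$. The terms are bounded as follows.

- The boundary terms are $O(1/N)$.
- The term with $\Delta^2a$ is $O(N_*/N^2)$.
- The nonlinear term is at least $-C/N_*$, since $\Delta a\ge-C/N_*$. Replacing $\operatorname{Hess}a$ by $A_{N_*}$ also costs $O(1/N_*)$.
- The terms with $f_1$ and $f_2$ are $O(B(N)/N)$. For $f_1$ we move $\gamma_a$ onto $f_1$.

Together with Proposition 5.3 and $N_{j+1}\sim N_j$, this gives
$$\Sigma\lesssim1+N_*\int\|u_{>N}\|^2_{A_{N_*}}\,dt\lesssim\varepsilon^{-2}+\varepsilon^{\sigma-1}\Sigma.$$
Choosing $\varepsilon$ small, we conclude that $\Sigma\lesssim1$.

Since $J\to\infty$, there are $j_0,j_1$ with $N_{j_0}=N_*$ and $N_{j_1}/N_*\to\infty$. Consider the block from $I_{j_0}$ to $I_{j_1}$, and again let $N=\varepsilon N_*$, with a new small $\varepsilon$. By Proposition 5.1, $e_N=o(1)$ on $I_{j_1}$. Hence $B(N)\lesssim\varepsilon^\sigma+o(1)$, and $N_*\|u_{>N}\|_2=o(1)$ on $I_{j_1}$.

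The term $F(u_{>N})$ does not affect the mass of $u_{>N}$. So by Proposition 5.2, $\|u_{>N}\|_2$ varies by $O(B(N)/N)$ over the block. Therefore
$$N_*\|u_{>N}\|_2\lesssim\varepsilon^{\sigma-1}+o(1)\qquad\text{on }I_{j_0}.$$
On the other hand, (5.2) and Bernstein's inequality give $1\lesssim\varepsilon^{3/2}+N_*\|u_{>N}\|_2$ at some time in $I_{j_0}$. For small $\varepsilon$ this is a contradiction. ∎

## 6. Concentration and frequency localization

**Lemma 6.1.** *Let $\|v\|_{X(I)},\|w\|_{X(I)}\lesssim1$, and define $\theta_K$ by $\|v_K\nabla w\|_{L^4L^2}=\theta_Kc_K(v)$. Then*
$$\|v^2\nabla w\|_{L^2L^2}^2\lesssim\sum_K\theta_Kc_K(v)^2,\tag{6.1}$$
$$\theta_K\lesssim\min\Big(1,\ (K^2|I|)^{1/4},\ \big(K\|w\|_{L^\infty L^2}+K^{-1}\big)^{1/2q}\Big).\tag{6.2}$$

*Proof.* For $K'\le K$, (3.3) and (1.2) give
$$\|v_Kv_{K'}\nabla w\|_{L^2L^2}\lesssim\min\big((K'/K)^{1/15},\theta_K\big)c_K(v)c_{K'}(v).$$
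Taking the geometric mean and using Schur's test, we obtain (6.1). The first two bounds in (6.2) follow from (1.2) and Bernstein's inequality.

For the third, divide $I$ into intervals $I'$ of length at most $K^{-2}$, all but one of that length. Cover $M$ with bounded overlap by balls $B$ of radius $1/K$. Let $g_{I'}(B)=\sup_{I'\times B}|v_K|$. Then
$$\sum_{I'}K^{-2}\|g_{I'}\|_{\ell^q}^4\lesssim c_K(v)^4.\tag{6.3}$$
For a free wave this follows from (3.2), applied to the waves $K^{-2j}\Delta^jv_K$, by (1.3) and the fundamental theorem of calculus in $t$. The general case follows by superposition.

Next put $\epsilon_B=K^2\int_{I'}\int_B|\nabla w|^2$, so that $\sum_B\epsilon_B\lesssim1$. Let $r$ be the distance to the centre of $B$. Apply (2.2) on $I'$ with $a=(K^{-2}+r^2)^{1/2}$, cut off at $r\sim1$. This weight satisfies
$$\operatorname{Hess}a\ge cK1_B-C,\qquad|\Delta^2a|\lesssim K^3,\qquad\|\gamma_af\|_2\lesssim\|f\|_{H^1},$$
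the last by Hardy's inequality. Since also $\epsilon_B\lesssim1$, we obtain
$$\epsilon_B\lesssim\epsilon:=K\|w\|_{L^\infty L^2}+K^{-1}.$$
Hölder's inequality now gives $\int_{I'}\|v_K\nabla w\|_2^2\lesssim K^{-2}\|g_{I'}\|_{\ell^q}^2\epsilon^{2/q}$. Also $\sup_{I'}\|v_K\nabla w\|_2^2\lesssim\|g_{I'}\|^2_{\ell^q}$. Multiply these two bounds and sum using (6.3). ∎

*Proof of Proposition 5.1.* **Concentration.** On $I_j$ we have $\|F(u)\|_{L^1L^2}\lesssim|I_j|^{1/4}\to0$. Hence $\|u^2\nabla u\|_{L^2L^2}\gtrsim1$. By (6.1) with $v=w=u$, some $K$ has $\theta_K\gtrsim1$. By (6.2), $K^2|I_j|\gtrsim1$, so $K\to\infty$.

Let $N_j=LK$, and split $u=e^{-H/N_j^2}u+w$, where $\|w\|_{L^\infty L^2}\lesssim1/N_j$. Use (3.2) and Hölder's inequality for the first part, and (6.2) for the second:
$$1\lesssim\theta_K\lesssim\big(K^{-3/2}\|\nabla e^{-H/N_j^2}u\|_{L^\infty(I_j\times M)}\big)^{2/q}+(L^{-1}+K^{-1})^{1/2q}.$$
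For a large constant $L$ this gives (5.2) at one time. It persists for a time $\gtrsim N_j^{-2}$, because $u_t$ is bounded in $H^{-1}$. By Bernstein's inequality, (5.2) also implies
$$\|u_{\le CN_j}(t)-u_{\le N_j/C}(t)\|_{H^1}\gtrsim1.\tag{6.4}$$

**Tightness.** Call a sequence in $H^1$ *tight at $K=K^{(n)}$* if the upper limit of its $H^1$ norm outside the frequencies $[K/C,CK]$ tends to zero as $C\to\infty$. We claim that for any times $t_n\in I_1\cup\dots\cup I_J$, a subsequence of $u(t_n)$ is tight at some $K$.

By small data theory, $\|u(t_n)\|_{H^1}\gtrsim1$. Suppose that tightness fails at the median frequency of this norm. The pigeonhole principle then gives
$$u(t_n)=u_{\le N}(t_n)+u_{>LN}(t_n)+o_{H^1}(1),\qquad L\to\infty,$$
where both pieces have norm $\gtrsim1$. The product of the two pieces tends to zero in $L^3$, so $\mathcal E$ is asymptotically additive. Each piece therefore has $\mathcal E\le\mathcal E_c-c$.

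It follows that the solutions $v$ and $w$ with these data are bounded in $X$ on the whole remaining time interval. By persistence and conservation of mass,
$$\|v\|_{L^\infty H^2}\lesssim N,\qquad c_K(v)\lesssim N/K,\qquad\|w\|_{L^\infty L^2}\lesssim1/(LN).$$

We show that $F(v+w)-F(v)-F(w)\to0$ in $L^1H^1$. This function and its gradient are bounded by
$$(|v|+|w|)^3\big(|vw|+|w\nabla v|+|v\nabla w|\big).$$
The first term is $o(1)$ in $L^1L^2$, since $w\to0$ in $L^\infty L^2$. For the second,
$$\|w\nabla v\|_2^2\le\|w\|_4^2\|\nabla v\|_4^2\lesssim\|v\|_\infty\|w\|_\infty\|v\|_{H^2}\|w\|_2,$$
so $\|w\nabla v\|_{L^4L^2}\lesssim L^{-1/2}$. For the third,
$$\|v\nabla w\|^2_{L^4L^2}\le\|v^2\nabla w\|_{L^2L^2}\|\nabla w\|_{L^\infty L^2},$$
and the sum in (6.1) tends to zero. Indeed, for $K\le K_1$ we use the second bound in (6.2). For $K_1<K\le L^{1/2}N$ we use the third. For larger $K$ we use $c_K(v)\lesssim N/K$. Then we let $K_1\to\infty$.

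By stability, $u$ is bounded in $X$ after time $t_n$. This is false, because the second half of the pieces lies after $t_n$. The claim is proved.

Tightness at $K$ propagates over intervals on which $\|u\|_X\lesssim1$. To see this, truncate the data to $[K/C,CK]$, and apply stability, conservation of mass and persistence. So, along any sequence of indices $j$, a subsequence of $u$ is tight at one $K$, uniformly on $I_j\cup I_{j+1}$. By (6.4), $N_j\sim K\sim N_{j+1}$. The remaining assertions follow by contradiction, since $e_K\lesssim\|u_{\le CK}\|_{H^1}+1/C$ for every $C\ge1$. ∎

## 7. The equation for the high frequencies

*Proof of Proposition 5.2.* Put
$$D(N)=\|\Pi_{\le N}F(u)\|_{L^1(\mathcal J;H^1)},\qquad a_K(t)=\|u_{\le K}\|_\infty^4+\|u_{\le K/2}\|^4_\infty+K^{12/q}\|u_K\|_q^4.$$
By (1.2) and (3.2), $\int_{I_j}a_K\lesssim1$. Subdividing $\mathcal J$ into intervals that each contribute at most $1$ to $D(K)$, we also get
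$$\int_{\mathcal J}a_K\lesssim\inf_{\mathcal J}e_K+D(K).\tag{7.1}$$
For $K\ge N$ we have $e_K\lesssim(K/N)e_N$, and hence
$$B(K)\lesssim(K/N)^\sigma B(N).\tag{7.2}$$

We expand $F(u)$ according to the second largest frequency. Let $G_K=F(u_{\le K})+F'(u_{\le K})u_{>K}$, where $F'$ is the real derivative. Then $F(u)=G_N+\sum_{K>N}(G_K-G_{K/2})$, and
$$|G_K-G_{K/2}|\lesssim(|u_K|+|u_{>K}|)\,|u_K|\,(|u_{\le K}|+|u_{\le K/2}|)^3.$$
With $1/r=1/2+1/q$, the right side has $L^r$ norm $O(K^{-1-3/q}e_Ka_K)$. Also $\|\Pi_{\le N}G_N\|_{H^1}\lesssim e_Na_N$. Bernstein's inequality gives
$$\|\Pi_{\le N}F(u)\|_{H^1}\lesssim\sum_{K\ge N}(N/K)^{1+3/q}e_Ka_K.$$

Integrate in time. On $I_j$, use $e_K\le\eta$ when $K\le\rho N_j$, and $\int_{I_j}e_Ka_K\lesssim1$ otherwise. By (7.1),
$$D(N)\le C\eta\sum_{K\ge N}(N/K)^{1+3/q}\big(B(K)+D(K)\big)+C_\rho B(N).$$
For each $n$ the number $C_*=\sup_ND(N)/B(N)$ is finite. By (7.2) it satisfies $C_*\le C\eta(1+C_*)+C_\rho$. Fixing $\eta$ small, we obtain
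$$D(N)+\int_{\mathcal J}a_N\lesssim B(N).$$
In particular $\|u_{\le N}\|_X\lesssim B(N)$.

Now take
$$f_1=F(u_{\le N})-\Pi_{\le N}F(u),\qquad f_2=F(u)-F(u_{\le N})-F(u_{>N}).$$
The bound for $f_1$ is immediate. We have $|f_2|\lesssim|u_{\le N}|^4|u_{>N}|+|u_{\le N}||u_{>N}|^4$. Telescoping gives $\|u_{>N}^4\|_2\lesssim\sum_{K>N}K^{-1}(a_K+a_N)^{3/4}$. By Hölder's inequality and (7.2),
$$\|f_2\|_{L^1L^2}\lesssim\sum_{K\ge N}K^{-1}(K/N)^{3\sigma/4}B(N)\lesssim B(N)/N.\qquad∎$$

## 8. Concentration forces turning

Suppose that Proposition 5.3 fails for a value $J_0$, to be chosen below. Write $N=N_j$, $A=A_{N_*}$ and $b=\phi_{N_*}$. We obtain a sequence of blocks $\mathcal J$ of $J_0$ intervals, and frequencies $N'=o(N)$, with
$$\int_{\mathcal J}\|u_{>N'}\|_A^2\,dt=o(1/N).\tag{8.1}$$
All the frequencies $N_i$ of the block are comparable to $N$, and $\|u\|_{X(\mathcal J)}$ is bounded. These two bounds depend on $J_0$.

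**Euclidean limits.** Given points $x=x^{(n)}$ with orthonormal bases of the tangent spaces, we use the coordinates $y\mapsto\exp_x(y/N)$. The rescaled metrics converge to the Euclidean metric in $C^\infty_{loc}$. The *transplant* of a Schwartz function $\psi$ is $N^{3/2}\psi(N\exp_x^{-1}\cdot)$, cut off at distance $1$ from $x$. By Duhamel's formula, transplanting intertwines $e^{it\Delta/N^2}$ with the Euclidean flow, up to $o(1)$ in $H^2_N$, for bounded $t$. Consequently weak limits in these coordinates commute with Schwartz functions of $H/N^2$. This applies also to $u$, whose low frequencies are negligible in $H^1$ by Proposition 5.1.

For each interval $I_i$ of the block, choose a time $t_i$ at which (5.2) holds. The functions
$$N^{-1/2}u\big(t_i+t/N^2,\exp_{x_i}(y/N)\big)$$
converge weakly at each time, and strongly in $C_tL^p_{loc}$ for $p<6$, on the limit of the rescaled block. The limit $V_i$ solves (1.1) on $\mathbb R^3$ and lies in $L^\infty\dot H^1\cap L^4L^\infty\subset L^{10}_{t,x}$. Since $F(V_i)\in L^1\dot H^1$, it is the solution given by Theorem 1.5. By (5.2), $c_0\le E(V_i)\le\mathcal E_c$, with $c_0>0$ independent of $J_0$.

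Call $i$ and $i'$ *simultaneous* if $N^2|t_i-t_{i'}|$ is bounded. The size of each class is bounded independently of $J_0$. Indeed, group the indices of a class according to whether $Nd(x_i,x_{i'})$ is bounded. Different groups carry disjoint parts of the energy at a common time, so there are at most $\mathcal E_c/c_0$ groups. The indices in one group share a limit $V$, up to symmetries. By (5.2), each of them contributes $\gtrsim1$ to $\|V\|^{10}_{L^{10}}$, on disjoint time intervals. Theorem 1.5 bounds their number.

Let $J_1$ be a large integer depending only on $\mathcal E_c$ and $c_0$. If $J_0$ is large enough, there are at least $J_1+1$ classes. We pick representatives of the first $J_1$ and relabel them $k=1,\dots,J_1$. Then $N^2(t_{k+1}-t_k)\to\infty$, and each $V_k$ is a weak limit for all positive times.

Choose $m\in C_c^\infty(0,\infty)$ with $0\le m(s)\le\sqrt s$ such that $\|m(-\Delta)V_{k,+}\|_2^2\ge c_0$ for every $k$. Choose $\psi_k\in C_c^\infty(\mathbb R^3)$ with
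$$\|\psi_k\|_2=1,\qquad\operatorname{Re}\langle m(-\Delta)V_{k,+},\psi_k\rangle\ge\sqrt{c_0}/2.$$
Put $P=m(H/N^2)$ and $\tilde u=NPu$. Then $\|\tilde u\|_2^2\le4\mathcal E_c$. We claim that
$$\int_{\mathcal J}\|\tilde u\|_A^2\,dt=o(N).\tag{8.2}$$

Let $z=1_{\mathcal J}u_{>N'}$. The function $(i\partial_t-H)z$ is a bounded $H^1$-valued measure in $t$. Moreover, uniformly in $s$,
$$\Big\|\frac{m(\omega/N^2)-m(s/N^2)}{\omega-s}\Big\|_{L^2_\omega}\lesssim N^{-1}.$$
By Plancherel's theorem, $Pz-m(i\partial_t/N^2)z=O(1/N)$ in $L^2H^1$. Since $A$ is independent of time, (8.1) now gives (8.2).

**Damped waves.** For a large constant $\Lambda$, let
$$\mathcal L=i\Delta+\frac\Lambda N\operatorname{div}(A\nabla).$$
Let $w_k$ solve $\partial_tw_k=\mathcal Lw_k$ for $t\ge t_k$, with data the transplant of $\psi_k$ at $x_k$. The flow is a contraction on $L^2$, and
$$\int\|w_k\|_A^2\,dt\le N/\Lambda.\tag{8.3}$$
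The damping is negligible for times $O(N^{-2})$. The following lemma, proved in Appendix II, says that $w_k$ does not refocus.

**Lemma 8.1.** *Let $t\in\mathcal J$ with $N^2(t-t_k)\to\infty$, and let $y=y^{(n)}$ be any points. Every weak limit $\psi$ of $N^{-3/2}w_k(t,\exp_y(\cdot/N))$ satisfies $\|\hat\psi\|_{L^1}\le\omega(\Lambda)$. Here $\omega$ depends on $\psi_k$, and $\omega(\Lambda)\to0$ as $\Lambda\to\infty$.*

Together with Euclidean dispersion for bounded rescaled times, this gives
$$\limsup_n\ \sup_{t\in\mathcal J,\ t\ge t_k+T/N^2}N^{-3/2}\|Pw_k(t)\|_\infty\longrightarrow0\qquad\text{as }T,\Lambda\to\infty.\tag{8.4}$$

**Conclusion.** At time $t_k+T/N^2$, the pairing $\langle\tilde u,w_k\rangle$ converges to $\langle m(-\Delta)V_k(T),e^{iT\Delta}\psi_k\rangle$. For large $T$, its real part is at least $\sqrt{c_0}/3$. Afterwards,
$$\frac d{dt}\langle\tilde u,w_k\rangle=-iN\langle F(u),Pw_k\rangle-\frac\Lambda N\int A(\nabla\tilde u,\nabla\bar w_k).$$
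By (8.2) and (8.3), the last term integrates to $o(1)$.

For the first term, (5.1) and Proposition 5.2 give
$$\|F(u)-F(u_{>\rho N})\|_{L^1H^1}\lesssim_{J_0}\|u_{\le\rho N}\|_X\lesssim B(\rho N).$$
By Proposition 5.1 this is as small as we please for small $\rho$, and so is its contribution to the pairing. Fix such a $\rho$. With $1/r=1/2+1/q$, (3.2) and (1.2) give
$$\|F(u_{>\rho N})\|_{L^1L^r}\le\|u_{>\rho N}\|_{L^\infty L^2}\|u_{>\rho N}\|_{L^4L^q}\|u_{>\rho N}\|^3_{L^4L^\infty}\lesssim_{\rho,J_0}N^{-1-3/q}.$$
Also $\|Pw_k\|_{r'}\lesssim\|Pw_k\|_\infty^{2/q}$. By (8.4), this contribution too is as small as we please when $T$ and $\Lambda$ are large.

At the final time of $\mathcal J$ we therefore have $\operatorname{Re}\langle\tilde u,w_k\rangle\ge\sqrt{c_0}/4$ for every $k$.

For $k<l$, Lemma 8.1 gives $\limsup|\langle w_k(t_l),w_l(t_l)\rangle|\lesssim\omega(\Lambda)\|\psi_l\|_1$. Add the waves one at a time, using the contraction property between the times $t_l$. For large $\Lambda$ this yields $\|\sum_kw_k\|_2^2\le J_1+1$ at the final time. Hence
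$$J_1\sqrt{c_0}/4\le2\sqrt{\mathcal E_c(J_1+1)}.$$
This is false for large $J_1$, which proves Proposition 5.3. ∎

## 9. Concluding remarks

The Euclidean range of lossless Strichartz estimates is not available under Definition 1.1. On $\mathbb R\times\mathbb S^2$, multiply a one-dimensional Gaussian solution by a highest weight spherical harmonic. This violates every estimate $L^2\to L^pL^r$ with $r>2$. We have not tried to optimize the exponent $q$ in (3.2).

The local theory of Section 5 does not use the sign of the nonlinearity. So the focusing quintic equation is locally well-posed in $H^1$ on the same manifolds, and globally for small $H^1$ data.

Our bounds hold on bounded time intervals, and we prove nothing about scattering. In particular, we do not settle the question raised in [J] of scattering for large non-trapping perturbations of $\mathbb R^3$.

## 10. Appendix I: Smoothing and the short-time estimate

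*Proof of Lemma 2.1.* We use the mollifier of [GW]. Let $h=N^{-1/2}$ and
$$\phi_N(x)=\int_{T_xM}\phi(\exp_xhv)\,\rho(|v|)\,dv,$$
where $\rho(|v|)$ is a smooth, compactly supported probability density. The bounds on $\phi_N-\phi$ follow from Taylor's formula, since odd terms integrate to zero. In a normal coordinate chart, two derivatives can be placed on $\phi$. After changing variables to $\exp_xhv$, each further derivative costs $h^{-1}$.

Now let $c(s)$ be a unit speed geodesic, $v(s)$ a parallel field along it, and $c_v(s)=\exp_{c(s)}hv(s)$. By convexity,
$$\frac{d^2}{ds^2}\phi(c_v)\ge\langle\nabla\phi(c_v),\nabla_s\dot c_v\rangle.$$
The acceleration $\nabla_s\dot c_v$ is a uniformly smooth function of $hv$ that vanishes at $0$, and $\nabla\phi$ is Lipschitz. So the right side is linear in $v$ up to $O(h^2)$. Integrating in $v$ gives $\operatorname{Hess}\phi_N\ge-Ch^2$, which implies the assertion about $A_N$. ∎

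*Proof of Lemma 4.1.* Let $\zeta=N^{-2}+it$ with $|t|\le\tau$. We first show that
$$e^{-\zeta H}(x,y)=(4\pi\zeta)^{-3/2}e^{-d(x,y)^2/4\zeta}a_\zeta(x,y)+O(1),\tag{10.1}$$
where $a_\zeta$ is bounded in $C^1$ and supported in $d\le1$.

Take the usual heat parametrix $E_{\zeta'}$, with terms up to order $\zeta'^4$, cut off at $d\sim1$. On the segment from $0$ to $\zeta$ we have $\operatorname{Re}(1/\zeta')\gtrsim|\zeta'|^{-2/21}$. The cutoff errors are therefore negligible, and $(\partial_{\zeta'}+H)E_{\zeta'}(\cdot,y)$ is bounded in $H^2$. Duhamel's formula along the segment and the embedding $H^2\subset L^\infty$ give (10.1).

In particular, $e^{-\zeta H}$ maps $L^{4/3}$ to $L^4$ with norm $O(|\zeta|^{-3/4})$. The $TT^*$ argument and Young's inequality give $\|S^{1/2}e^{it\Delta}f\|_{L^4(I;L^4)}\lesssim N^{1/4}\|f\|_2$. Since $S^{1/2}$ maps $H_N^{-2}$ to $L^2$, the first assertion follows by Duhamel's formula.

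Let $\|f\|_*=\sup_c\|f\|_{L^2(c)}$, where $c$ ranges over the integral curves $c:[-\lambda,\lambda]\to M$ of $\nabla b$ with $c(0)\in\Omega$. These curves have speed comparable to $1$ and bounded acceleration. We claim that the kernel (10.1) defines an operator $T:L^2(c')\to L^2(c)$ with
$$\|T\|\lesssim N^2\langle N^2t\rangle^{-7/8}.\tag{10.2}$$

The $O(1)$ term is harmless. The main term is negligible if the curves are more than $\lambda^{1/2}$ apart. For $|t|\le N^{-2}$ the claim follows from Schur's test.

In the remaining case the curves are nearly parallel. So $\Phi(s,s')=d(c(s),c'(s'))^2$ satisfies $|\partial_s\partial_{s'}\Phi|\sim1$ and $|\partial_s^2\partial_{s'}\Phi|\lesssim1$. The kernel oscillates like $e^{i\omega\Phi}$ with $|\omega|\sim1/|t|$, and has a Gaussian envelope of width $w=N|t|$. One integration by parts bounds the kernel of $T^*T$ by
$$C|t|^{-3}\min\Big(w,\frac{|t|}{|s'-s''|}\Big)e^{-c|s'-s''|^2/w^2}.$$
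Bound the minimum by $w^{1/4}(|t|/|s'-s''|)^{3/4}$. Schur's test then gives $\|T\|^2\lesssim N^{1/2}|t|^{-7/4}$, which is (10.2).

Now apply the $TT^*$ argument with a curve depending measurably on time, followed by Young's inequality and Duhamel's formula. For $3\le p\le6$ we obtain
$$\big\|\,\|Sz\|_*\big\|_{L^p(I)}\lesssim N^{1-2/p}\|z\|_Y.\tag{10.3}$$

For a function $V$ on such a curve and $\kappa\in\mathbb C$,
$$\partial_s|V|^2=2\operatorname{Re}\big(\bar V(\partial_s-i\kappa)V\big)+2\operatorname{Re}(i\kappa)|V|^2.$$
Integrate over the half of the curve on which the last term has the favourable sign, and average over the endpoint. This gives
$$\|V\|^2_{L^\infty(\Omega)}\lesssim\|V\|_*\big(\|(\gamma-\kappa)V\|_*+\lambda^{-1}\|V\|_*\big).\tag{10.4}$$

Take $V=Sz$, and write $(\gamma-\kappa)Sz=S(\gamma-\kappa)z+[\gamma,S]z$. Up to sign,
$$[\gamma,S]=\int_0^{N^{-2}}e^{-(N^{-2}-r)H}[\Delta,\gamma]e^{-rH}\,dr.$$
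By (2.1), $[\Delta,\gamma]$ maps $H_N^s$ to $H_N^{s-2}$ with norm $O(N^2)$ for $0\le s\le4$. Hence $[\gamma,S]$ is bounded from $L^2$ to $H_N^2$. By (1.3), $\|f\|_*\lesssim N\|f\|_{H_N^2}$. Therefore
$$\big\|\,\|[\gamma,S]z\|_*\big\|_{L^p(I)}\lesssim N\tau^{1/p}\le N^{1-2/p}N^{1/3}.$$
Both $N^{1/3}$ and $\lambda^{-1}$ are at most $\lambda N^{1/2}$. So (4.1) follows from (10.3) and (10.4). ∎

## 11. Appendix II: Dispersion of damped waves

*Proof of Lemma 8.1.* Take $t_k=0$, write $w=w_k$ and $\gamma=\gamma_b$, and recall that $t\to0$. Since $N_*\le N$, we have $|\nabla^jA|\lesssim N^{j/2}$. For fixed $\Lambda$ and large $N$,
$$\|f\|_2+N^{-2}\|\mathcal Lf\|_2\sim\|f\|_{H_N^2}.$$
So $e^{t\mathcal L}$ is bounded on $H_N^s$ for $0\le s\le2$, uniformly in $\Lambda$. In particular $\|\psi\|_{H^2}\lesssim1$.

A non-negative function $f$ on $\mathbb R$ with $|f''|\le C$ satisfies $|f'|^2\le2Cf$. Apply this to $A(v,v)$ for parallel fields $v$ along geodesics, and polarize. The result is
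$$|\nabla A(v,v')|\lesssim N^{1/2}\big(A(v,v)^{1/2}|v'|+A(v',v')^{1/2}|v|\big).\tag{11.1}$$

**The velocity is almost conserved.** Let $r(t)=\gamma w(t)-e^{t\mathcal L}\gamma w(0)$. Then
$$\partial_tr=\mathcal Lr+[\gamma,\mathcal L]w,\qquad r(0)=0,\qquad\|r\|_{H_N^1}\lesssim N.$$
By (2.1),
$$|\langle[\gamma,\Delta]w,r\rangle|\le2\|w\|_A\|r\|_A+CN^2.$$
In the form $\langle[\gamma,\operatorname{div}A\nabla]w,r\rangle$, the derivative falls on $A$, on $\nabla b$ or on $\Delta b$. By (11.1), this form is $O(N^{5/2}\|w\|_A+N^{3/2}\|r\|_A)$.

In the energy identity for $r$, absorb the terms containing $\|r\|_A$ into the dissipation $\frac\Lambda N\|r\|_A^2$. Using (8.3), we get
$$\sup_{[0,t]}\|r\|_2^2\lesssim\frac N\Lambda\int\|w\|_A^2+\Lambda N^{3/2}\int\|w\|_A+\Lambda tN^2\lesssim N^2\big(\Lambda^{-2}+o(1)\big).$$

Let $\tilde b=b-b(x_k)$. By (2.1), $(\partial_t-\mathcal L)(\tilde bw)=2\gamma w+O_{L^2}(\Lambda)$, and $\|\tilde bw(0)\|_2\lesssim1/N$. Duhamel's formula gives
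$$\|(\tilde b-2t\gamma)w(t)\|_2\lesssim N^{-1}+Nt\big(\Lambda^{-1}+o(1)\big).\tag{11.2}$$

Divide by $2Nt$ and pass to the limit at $y$. Since $N^2t\to\infty$, the function $\tilde b/2Nt$ is asymptotically constant on balls of radius $O(1/N)$. So either $\psi=0$, or
$$\|(e\cdot\xi-v)\hat\psi\|_2\lesssim1/\Lambda\qquad\text{for some }v\in\mathbb R,\quad e=\lim\nabla b(y).$$
If $y\notin K_0$, then $|e|\gtrsim1$. Split frequency space into the region $|\xi|>R$, the slab $|e\cdot\xi-v|\le\Lambda^{-1/2}$ and the rest. This gives
$$\|\hat\psi\|_1\lesssim R^{-1/2}+R\Lambda^{-1/4}+R^{3/2}\Lambda^{-1/2},$$
which suffices with $R=\Lambda^{1/8}$.

**Points near the critical set.** Suppose now that $y\to y_\infty\in K_0$.

If $Nt\to0$, repeat the argument with $b$ replaced by a fixed function in $C_c^\infty$ whose gradient does not vanish at $y_\infty$. The crude bound $\|[\gamma,\mathcal L]w\|_2\lesssim N^2$ gives $\|r\|_2=o(N)$. Then (11.2) holds without the term $\Lambda^{-1}$, and $\psi=0$.

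Otherwise $Nt\to s_0\in(0,\infty]$. Let $\mu_s$ be the semiclassical defect measure of $w(t-s/N)$, with parameter $1/N$. Then
$$\mu_0\ge(2\pi)^{-3}\delta_{y_\infty}\otimes|\hat\psi|^2d\xi.$$
We have $A\to\operatorname{Hess}\phi$ in $C^\infty_{loc}$. By the standard commutator calculation [Zw, Chapter 5], these measures are transported forward in time by the Hamilton flow of $|\xi|^2$, and damped at the rate $2\Lambda\operatorname{Hess}\phi(\xi,\xi)$.

If $s_0=\infty$, apply (2.3) to the backward geodesics from $y_\infty$. This gives
$$\int_{|\xi|\ge\rho}|\hat\psi|^2\lesssim e^{-c\Lambda\rho}\qquad\text{for all }\rho>0.$$
Together with the $H^2$ bound, this shows that $\|\hat\psi\|_1\to0$ as $\Lambda\to\infty$.

If $s_0<\infty$, we use the observation that different speeds cannot refocus at the same time; it appears in [J], where it is attributed to Tataru. The initial measure is zero if $x_k$ tends to infinity. Otherwise it is an absolutely continuous measure on the fibre over $x_\infty=\lim x_k$. The set $\{\xi:\exp_{x_\infty}(2s_0\xi)=y_\infty\}$ meets each ray in a discrete set, so it has measure zero. Hence $\mu_0$ gives no mass to the fibre over $y_\infty$, and $\psi=0$. ∎

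## References

[BSS] M. Blair, H. Smith, C. Sogge, *Strichartz estimates and the nonlinear Schrödinger equation on manifolds with boundary*, Math. Ann. 354 (2012).

[Bou] J.-M. Bouclet, *Strichartz estimates on asymptotically hyperbolic manifolds*, Anal. PDE 4 (2011).

[Bo] J. Bourgain, *Global wellposedness of defocusing critical nonlinear Schrödinger equation in the radial case*, J. Amer. Math. Soc. 12 (1999).

[BGT] N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004).

[BGH] N. Burq, C. Guillarmou, A. Hassell, *Strichartz estimates without loss on manifolds with hyperbolic trapped geodesics*, Geom. Funct. Anal. 20 (2010).

[CKSTT1] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global existence and scattering for rough solutions of a nonlinear Schrödinger equation on $\mathbb R^3$*, Comm. Pure Appl. Math. 57 (2004).

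[CKSTT2] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global well-posedness and scattering for the energy-critical nonlinear Schrödinger equation in $\mathbb R^3$*, Ann. of Math. 167 (2008).

[CKS] W. Craig, T. Kappeler, W. Strauss, *Microlocal dispersive smoothing for the Schrödinger equation*, Comm. Pure Appl. Math. 48 (1995).

[Dod] B. Dodson, *Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schrödinger equation when $d\ge3$*, J. Amer. Math. Soc. 25 (2012).

[Doi] S. Doi, *Smoothing effects of Schrödinger evolution groups on Riemannian manifolds*, Duke Math. J. 82 (1996).

[GW] R. Greene, H. Wu, *$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions*, Ann. Sci. École Norm. Sup. 12 (1979).

[HTW1] A. Hassell, T. Tao, J. Wunsch, *A Strichartz inequality for the Schrödinger equation on non-trapping asymptotically conic manifolds*, arXiv:math/0312225.

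[HTW2] A. Hassell, T. Tao, J. Wunsch, *Sharp Strichartz estimates on nontrapping asymptotically conic manifolds*, Amer. J. Math. 128 (2006).

[HZ] A. Hassell, J. Zhang, *Global-in-time Strichartz estimates on nontrapping, asymptotically conic manifolds*, Anal. PDE 9 (2016).

[HSTZ] X. Huang, C. Sogge, Z. Tao, Z. Zhang, *Lossless Strichartz and spectral projection estimates on unbounded manifolds*, arXiv:2504.07238.

[IP] A. Ionescu, B. Pausader, *The energy-critical defocusing NLS on $\mathbb T^3$*, Duke Math. J. 161 (2012).

[IPS] A. Ionescu, B. Pausader, G. Staffilani, *On the global well-posedness of energy-critical Schrödinger equations in curved spaces*, Anal. PDE 5 (2012).

[J] C. Jao, *The quintic NLS on perturbations of $\mathbb R^3$*, arXiv:1607.03851.

[KV] R. Killip, M. Visan, *Global well-posedness and scattering for the defocusing quintic NLS in three dimensions*, Anal. PDE 5 (2012).

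[KVZ] R. Killip, M. Visan, X. Zhang, *Quintic NLS in the exterior of a strictly convex obstacle*, Amer. J. Math. 138 (2016).

[PTW] B. Pausader, N. Tzvetkov, X. Wang, *Global regularity for the energy-critical NLS on $\mathbb S^3$*, Ann. Inst. H. Poincaré Anal. Non Linéaire 31 (2014).

[PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[ST] G. Staffilani, D. Tataru, *Strichartz estimates for a Schrödinger operator with nonsmooth coefficients*, Comm. Partial Differential Equations 27 (2002).

[Zh] Z. Zhang, *Strichartz and spectral projection estimates on asymptotically conic manifolds*, arXiv:2605.07629.

[Zw] M. Zworski, *Semiclassical Analysis*, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.
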